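\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\one}{\mathbf 1}
\let\si=\sigma
\let\la=\lambda

\begin{document}

\title{The sharp matrix $A_2$ bound for the Carleson operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the norm of the Carleson operator on the matrix weighted space $L^2(W)$ is at most $c[W]_{A_2}^{3/2}$. The exponent is the same as for the Hilbert transform, and it cannot be lowered. The result holds for the maximal linear modulation of every Calder\'on-Zygmund operator on $\mathbb R^n$. The main step is an entropy inequality, which also gives the sharp linear bound for the maximally modulated square function.
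\end{abstract}

\maketitle

\section{Introduction}

Put $\cM^\xi f(x)={\rm e}^{2\pi i\xi\cdot x}f(x)$, and let $H$ be the Hilbert transform. The Carleson operator
$$\mathcal Cf=\sup_{\xi}|H(\cM^\xi f)|$$
is bounded on $L^p$ for $1<p<\infty$ by the theorems of Carleson \cite{C} and Hunt \cite{Hu}. It is bounded on $L^p(w)$ for $w\in A_p$ by the theorem of Hunt-Young \cite{HY}.

Lerner \cite{L} asked for the sharp dependence of $\|\mathcal C\|_{L^p(w)}$ on $[w]_{A_p}$. He obtained the exponent $\max(p',\frac2{p-1})$, up to an iterated logarithm. The logarithm was removed by Di Plinio-Fragkos \cite{DF}; see also \cite{DL}. For $p=2$ this is a quadratic bound, while the bound for $H$ is linear. These proofs pass through endpoint estimates, and taking the supremum over $\xi$ costs a full power of the $A_2$ constant. Lerner gave a conditional argument that this cost is necessary.

We solve the $A_2$ problem in the class of matrix weights. There the supremum over $\xi$ turns out to cost nothing.

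A matrix weight is a locally integrable function $W$ on $\mathbb R^n$ whose values are positive definite $d\times d$ matrices. Write $\av{f}_Q$ for the mean of $f$ over a cube $Q$, and set
$$\|f\|_{L^2(W)}=\|W^{1/2}f\|_{L^2},\qquad
[W]_{A_2}=\sup_Q\big\|\av W_Q^{1/2}\av{W^{-1}}_Q^{1/2}\big\|^2 .$$
Let $[W]_{A_\infty}$ be the supremum over $e\ne0$ of the Fujii-Wilson $A_\infty$ constants of the scalar weights $(We,e)$. The $A_2$ constants of $(We,e)$ and $(W^{-1}e,e)$ are at most $[W]_{A_2}$. Hence
$$q_W:=[W]_{A_\infty}+[W^{-1}]_{A_\infty}\le c(n)[W]_{A_2}.$$

By a Calder\'on-Zygmund operator we mean an $L^2$ bounded operator whose kernel satisfies the standard size condition and the standard H\"older condition, with some exponent $\delta>0$, in both variables. It acts on vector functions coordinatewise. Without modulations the following is known.

\vskip 2mm
\noindent{\bf Theorem A.}
\begin{enumerate}
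\renewcommand{\labelenumi}{(\roman{enumi})}
\item Every Calder\'on-Zygmund operator $T$ satisfies
$$\|T\|_{L^2(W)}\le c(n,d,T)[W]_{A_2}^{3/2}.$$
\item For all large $A$ there is a $2\times2$ weight $W$ on $\mathbb R$ with $[W]_{A_2}\le A$ and $\|H\|_{L^2(W)}\ge cA^{3/2}$.
\end{enumerate}
\vskip 2mm

Part (i) is due to Nazarov-Petermichl-Treil-Volberg \cite{NPTV}, and part (ii) to Domelevo-Petermichl-Treil-Volberg \cite{DPTV}.

In our results $f$ is a bounded $\mathbb C^d$-valued function with compact support. Suprema over $\xi$ are lattice suprema, so only finite sets of $\xi$ matter.

\begin{theorem}\label{main}
Let $T$ be a Calder\'on-Zygmund operator on $\mathbb R^n$, and let $W\in A_2$. Then
$$\Big\|\sup_{\xi\in\mathbb R^n}\big|W^{1/2}T(\cM^\xi f)\big|\Big\|_{L^2}
\le c(n,d,T)\,[W]_{A_2}^{1/2}\,q_W\,\|f\|_{L^2(W)}.$$
\end{theorem}

Taking $\xi=0$ and using part (ii) of Theorem A, we obtain the exact order of growth.

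\begin{cor}\label{carl}
Let $\mathcal C_Wf=\sup_\xi|W^{1/2}H(\cM^\xi f)|$. For $d\ge2$ and large $A$,
$$\sup_{[W]_{A_2}\le A}\|\mathcal C_W\|_{L^2(W)\to L^2}\simeq A^{3/2},$$
with constants depending only on $d$.
\end{cor}

Theorem \ref{main} rests on a local form of the next result. Here $\Delta_Q$ is the martingale difference on a dyadic cube $Q$.

\begin{theorem}\label{square}
For $W\in A_2$,
$$\int_{\mathbb R^n}\sup_{\xi}\sum_Q\big|W^{1/2}\Delta_Q(\cM^\xi f)\big|^2dx
\le c(n,d)\,[W]_{A_2}\,q_W\,\|f\|_{L^2(W)}^2 .$$
\end{theorem}

Thus the maximally modulated square function obeys a linear $A_2$ bound. For $\xi=0$ this is the sharp theorem of Hyt\"onen-Petermichl-Volberg \cite{HPV}.

\begin{remark}
No a priori bound for the modulated operator is assumed, and the Carleson-Hunt theorem is not used. For $d=1$, Theorem \ref{main} lowers the exponent $2$ of \cite{L,DF} to $3/2$. We do not determine the best exponent for scalar weights; see Section \ref{last}.
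\end{remark}

\begin{remark}
Sparse domination by $L^r$ averages charges a factor $r'$ to every cube of the sparse family. We charge each cube only the decrease of an entropy across it, and these charges telescope. The entropy must be unaffected by the rotation of the eigenvectors of $W$. We therefore attach it to a power of the scalar function $|W^{1/2}f|$, and prove an inequality that tolerates a different unbounded multiplier on each cube (Proposition \ref{ent}).
\end{remark}

\begin{remark}
Several ingredients come from earlier work.
\begin{itemize}
\item Telescoping of box norms goes back to Kova\v c \cite{Ko}.
\item The entropy function of a norm comes from Lozanovskii's factorization; see \cite{Ka,OS}.
\item Proposition \ref{point} is an inequality of Chang-Wilson-Wolff type \cite{CWW}. Its proof replaces all frequencies, outside an exceptional set, by a short list. This point of view originates in \cite{C} and is also that of Fragkos-Krause \cite{FK}.
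\item Dyadic shifts and information estimates are combined, in a different way, in the recent preprint \cite{O} on convergence in $L\log L$. We use no result of that preprint.
\end{itemize}
\end{remark}

Section 2 contains the entropy estimate. Theorem \ref{square} is proved in Section 3, and Theorem \ref{main} in Section 4. Section 5 discusses scalar weights.

We write $X\lesssim Y$ if $X\le CY$ with $C$ depending only on $n$ and $d$. The letters $c,C$ denote positive constants of the same kind. We put $\si(Q)=\int_Q\si$ and $0\log0=0$.

\section{An entropy estimate for modulated martingales}

\subsection{The entropy functional}
Let $\Omega=\Omega_1\times\dots\times\Omega_N$ be a product of finite sets, with the uniform measure. A cube of generation $k$ is obtained by fixing the first $k$ coordinates. Cubes of generation $N$ are called leaves. If $I$ is not a leaf and $J$ runs over its children, put
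$$\Delta_If=\sum_J(\av f_J-\av f_I)\one_J,\qquad \delta_I(f)=\av{|\Delta_If|}_I .$$
A \emph{product function} is a function $\chi(y)=\prod_j\chi_j(y_j)$ with $|\chi_j|=1$. A measure $\nu$ on the set of product functions is \emph{admissible} if it is non-negative, finitely supported, and of mass $\|\nu\|\le1$. All constants in this section are absolute.

Fix a cube $I$. Distribute the coordinates that are free in $I$ between two groups, independently and with equal probabilities. A point of $I$ becomes a pair $(u,v)$. A product function becomes a constant multiple of $\alpha(u)\beta(v)$, where $\alpha$ and $\beta$ collect its factors in the two groups. For $\rho\ge0$ and admissible $\nu$, let
$$G(v,v')=\E_u\,\rho(u,v)\rho(u,v'),\qquad
\Phi^\nu(v,v')=\int\beta(v)\overline{\beta(v')}\,d\nu(\chi).$$
Put $\eta=1/100$ and $\gamma(z)=1+\eta(\operatorname{Re}z+|z|^2)$. On the unit disc, $0.99\le\gamma\le1.02$, and $\gamma$ is $3\eta$-Lipschitz. Define
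$$B_I^\nu(\rho)=\E\,G^2\gamma(\Phi^\nu),$$
where $\E$ averages over the splitting and over independent uniform $v,v'$. For $\si\ge0$ define
\begin{align*}
H_I^\nu(\si)&=\max\{\av{\si\log\rho}_I:\ \rho\ge0,\ B_I^\nu(\rho)\le1\},\\
\Ent_I(\si)&=\max\{\av{\si\log\rho}_I:\ \rho\ge0,\ \av\rho_I\le1\}
=\av{\si\log(\si/\av\si_I)}_I,\\
\cE_I(\si)&=H_I^0(\si)+\Ent_I(\si).
\end{align*}
Since $B_I^\nu$ is homogeneous of degree four, the bounds on $\gamma$ give
\begin{equation}\label{lip}
|H_I^\nu(\si)-H_I^{\nu'}(\si)|\le\av\si_I\|\nu-\nu'\|.
\end{equation}

For a fixed splitting, $\E_{v,v'}G^2$ is the fourth power of a normalized Schatten norm of the matrix $\rho(u,v)$. Hence $B_I^0(\rho)^{1/4}$ is a norm. It equals $1$ at $\rho=1$ and dominates $\av\rho_I$. Therefore
\begin{equation}\label{size}
0\le\cE_I(\si)\le2\Ent_I(\si).
\end{equation}
Next, let $\si=\sum\si_j$, $m_j=\av{\si_j}_I$ and $m=\av\si_I$. Then
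\begin{equation}\label{add}
\cE_I(\si)\le\sum_j\cE_I(\si_j)\le\cE_I(\si)+2\sum_jm_j\log\frac m{m_j}.
\end{equation}
Indeed, $H_I^0$ and $\Ent_I$ are maxima of linear functions of $\si$, which gives the first inequality. For the second, take maximizers $\rho_j$ for $\si_j$ and test with $\sum(m_j/m)\rho_j$. This is allowed because both constraints on $\rho$ are convex.

\subsection{One step of the martingale}

\begin{lemma}\label{step}
Let $I$ have children $I_a$, and let $\E_a$ be the average over them. Put $m=\av\si_I>0$ and $m_a=\av\si_{I_a}$. Suppose that $\nu$ and all $\nu_a$ are admissible, and that $\nu\ge\nu_*:=\E_a\nu_a$. Then
\begin{multline*}
\frac cm\int\delta_I(\si\chi)^2d\nu(\chi)\\
\le H_I^\nu(\si)-\E_aH_{I_a}^{\nu_a}(\si)+\E_am_a\log\frac{m_a}m+2m\|\nu-\nu_*\|.
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{lip} and the bound $\delta_I(\si\chi)\le2m$, we may assume that $\nu=\nu_*$. Choose a maximizer $\rho_a$ for $H_{I_a}^{\nu_a}(\si)$ with $B_{I_a}^{\nu_a}(\rho_a)=1$. Let $\rho$ be equal to $\rho_a$ on $I_a$.

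In the rest of the proof $u,v$ refer to the coordinates that are free in the children. The symbol $\E$ also averages over two independent indices $a,b$. Up to a unimodular constant independent of $a$, we have $\chi=c_a\alpha(u)\beta(v)$ on $I_a$, where $|c_a|=1$. Introduce the following functions of $(v,v')$:
\begin{align*}
G_{ab}&=\E_u\,\rho_a(u,v)\rho_b(u,v'),& G_a&=G_{aa},& G_*&=\E_aG_a,\\
\Phi_{ab}&=\int c_a\bar c_b\,\beta(v)\overline{\beta(v')}\,d\nu,&\Phi_a&=\Phi^{\nu_a},&\Phi&=\E_a\Phi_a,\\
Y_a&=c_a\E_u\,\alpha(u)\rho_a(u,v)\rho_a(u,v'),&Y_*&=\E_aY_a.
\end{align*}
Note that $\Phi_{aa}=\Phi$ and $|Y_a|\le G_a$. Put
$$X_1=\E(G_a-G_*)^2,\quad X_2=\E\,G_a^2|\Phi_a-\Phi|^2,\quad X_3=\int\E|Y_a-Y_*|^2d\nu,$$
and $X=X_1+X_2+X_3$.

\emph{Step 1: $X$ is controlled by the decrease of $H$.}
The first free coordinate of $I$ falls into either group with probability $1/2$. Hence
\begin{equation}\label{split}
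B_I^\nu(\rho)=\tfrac12\E\,G_*^2\gamma(\Phi)+\tfrac12\E\,G_{ab}^2\gamma(\Phi_{ab}).
\end{equation}
For a single product function put $Z_a(u,u')=\E_v\beta(v)\rho_a(u,v)\rho_a(u',v)$. Expanding the square gives
$$\E_{v,v'}G_{ab}^2\beta(v)\overline{\beta(v')}=\E_{u,u'}Z_a\overline{Z_b}.$$
Interchanging the two groups preserves the law of the splitting and turns $c_aZ_a$ into $Y_a$. Thus
\begin{equation}\label{var}
\E\,G_a^2\beta(v)\overline{\beta(v')}-\E\,G_{ab}^2c_a\bar c_b\beta(v)\overline{\beta(v')}=\E|Y_a-Y_*|^2\ge0.
\end{equation}
Let $\tilde\nu$ be the image of $\nu\otimes\nu$ under $(\chi,\chi')\mapsto\chi\overline{\chi'}$. Then $\gamma(\Phi_{ab})$ is the real part of the integral of $c_a\bar c_b\beta(v)\overline{\beta(v')}$ against $\eta\nu+\eta\tilde\nu$ plus a unit mass at $\chi=1$. Integrating \eqref{var} against this measure, we get
$$\E\,G_{ab}^2\gamma(\Phi_{ab})\le\E\,G_a^2\gamma(\Phi)-\eta X_3.$$
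Together with \eqref{split}, this yields
\begin{equation}\label{up}
B_I^\nu(\rho)\le\E\,G_a^2\gamma(\Phi)-0.49X_1-\tfrac\eta2X_3.
\end{equation}

On the other hand, $\gamma(\Phi_a)=\gamma(\Phi)+\eta L_a+\eta|\Phi_a-\Phi|^2$, where
$$L_a=\operatorname{Re}\big((1+2\overline\Phi)(\Phi_a-\Phi)\big).$$
We have $\E_aL_a=0$ and $|L_a|\le3|\Phi_a-\Phi|\le6$. Since
$$G_a^2-G_*^2=2G_a(G_a-G_*)-(G_a-G_*)^2,$$
it follows that
$$|\E\,G_a^2L_a|=|\E(G_a^2-G_*^2)L_a|\le6\sqrt{X_1X_2}+6X_1\le\tfrac12X_2+24X_1.$$
Consequently,
$$1=\E\,G_a^2\gamma(\Phi_a)\ge\E\,G_a^2\gamma(\Phi)+\tfrac\eta2X_2-0.24X_1.$$
Comparing with \eqref{up}, we obtain $B_I^\nu(\rho)\le1-X/200$. Test $H_I^\nu$ with $\rho/B_I^\nu(\rho)^{1/4}$. This gives
\begin{equation}\label{drop}
H_I^\nu(\si)-\E_aH_{I_a}^{\nu_a}(\si)\ge mX/800.
\end{equation}

\emph{Step 2: the martingale differences are controlled by $X$.}
For real $\psi$, the function
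$$t\mapsto\av{\si\log(\rho_a{\rm e}^{t\psi})}_{I_a}-\frac{m_a}4\log B_{I_a}^{\nu_a}(\rho_a{\rm e}^{t\psi})$$
has a maximum at $t=0$. The weight $\gamma(\Phi_a)$ is symmetric in $v,v'$, so the four factors $\rho_a$ contribute equally to the derivative. Hence
$$\av{\si\psi}_{I_a}=m_a\E'\big[\gamma(\Phi_a)G_a\,\E_u\psi(u,v)\rho_a(u,v)\rho_a(u,v')\big],$$
where $\E'$ averages over the splitting and $v,v'$ only. By linearity this also holds for complex $\psi$. Thus $\av{\si\chi}_{I_a}=m_a\theta_a$, where
$$\theta_a=\E'\,\gamma(\Phi_a)G_a\beta(v)Y_a,\qquad|\theta_a|\le1.$$
Put $\theta_*=\E'\gamma(\Phi)G_*\beta(v)Y_*$. We have $\E'G_a^2\le2$ and
$$|\gamma(\Phi_a)G_a-\gamma(\Phi)G_*|\le G_a|\Phi_a-\Phi|+2|G_a-G_*|.$$
By Cauchy-Schwarz, $\int\E_a|\theta_a-\theta_*|^2d\nu\le CX$. Finally,
$$\delta_I(\si\chi)\le2\E_a|m_a\theta_a-m\theta_*|\le2\E_a|m_a-m|+2m\E_a|\theta_a-\theta_*|.$$
Pinsker's inequality gives $(\E_a|m_a-m|)^2\le2m\,\E_am_a\log(m_a/m)$. The lemma now follows from \eqref{drop}.
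\end{proof}

\subsection{Summation over a tree}
A \emph{tree} with top $R$ is a family $\cT$ of non-leaf subcubes of $R$ that contains, with each of its members $I$, all cubes between $I$ and $R$. Its \emph{ends} are the children of its members that do not belong to $\cT$. If $\cT\ne\emptyset$, the ends partition $R$. We put
$$\partial_\cT(\si)=|R|\cE_R(\si)-\sum_{J\text{ an end}}|J|\cE_J(\si).$$

\begin{prop}\label{ent}
Let $\cT$ be a non-empty tree with top $R$. Let $\si,w\ge0$, and let $F$ be a complex function that vanishes where $\si$ does. Assume that for all $I\in\cT$,
$$\av w_I\le1,\qquad\av\si_I\le6\av\si_R,\qquad\av{|F|^2/\si}_I\le\Theta .$$
Then, for any choice of product functions $\chi_x$, $x\in R$,
$$\frac c\Theta\sum_{I\in\cT}\int_I\delta_I(F\chi_x)^2w(x)\,dx\le\partial_\cT(\si)+C\si(R).$$
\end{prop}

\begin{proof}
We may assume that $F$ is real and $\si(R)>0$. For $I\in\cT$, let $\nu_I$ be the image of $w\one_Idx/|I|$ under $x\mapsto\chi_x$. For the ends put $\nu_J=0$. These measures are admissible. Let $\varepsilon_I$ be the mass of the difference between $\nu_I$ and the average of the measures of its children. Then
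$$\sum_{I\in\cT}|I|\varepsilon_I=w(R)\le|R|.$$

We first show that for any $\tau\ge0$ and any real $\phi$ with $|\phi|\le1$,
\begin{equation}\label{bdd}
c\sum_{I\in\cT}\int_I\frac{\delta_I(\phi\tau\chi_x)^2}{\av\tau_I}\,w(x)dx
\le\partial_\cT(\tau)+C\tau(R)+2\sum_{I\in\cT}\varepsilon_I\tau(I).
\end{equation}
Terms with $\av\tau_I=0$ are omitted. Append a last coordinate $z\in\{-1,1\}$ to $\Omega$, and put
$$\tilde\tau(y,z)=\tau(y)(1+\phi(y)z),\qquad\tilde\chi(y,z)=\chi(y)z.$$
On the old cubes, $\tilde\tau$ and $\tilde\tau\tilde\chi$ have the same means as $\tau$ and $\phi\tau\chi$. Moreover,
$$H_I^0(\tau)\le H_I^0(\tilde\tau)\le H_I^0(\tau)+\av\tau_I\log2.$$
For the first inequality, use test functions independent of $z$. For the second, note that $\rho\le2\E_z\rho$, and that averaging in $z$ does not increase the norm $(B_I^0)^{1/4}$.

Apply Lemma \ref{step} to $\tilde\tau$ and the product functions $\tilde\chi_x$. Multiply by $|I|$ and sum over $\cT$. The terms with $H$ telescope. So do the terms
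$$\E_am_a\log(m_a/m)=\Ent_I(\tau)-\E_a\Ent_{I_a}(\tau).$$
Using \eqref{lip} at the top, we obtain \eqref{bdd}.

Now let $t^2=\Theta/\av\si_R$. Let $\si_0$ be the restriction of $\si$ to $\{|F|\le t\si\}$. For $j\ge1$ let $\si_j$ be its restriction to $\{2^{j-1}t\si<|F|\le2^jt\si\}$. Then $F=\sum_j2^jt\phi_j\si_j$ with $|\phi_j|\le1$, and
\begin{equation}\label{geo}
\sum_j4^jt^2\av{\si_j}_I\le t^2\av\si_I+4\av{|F|^2/\si}_I\le10\Theta\qquad(I\in\cT).
\end{equation}
By Cauchy-Schwarz,
$$\delta_I(F\chi)^2\le10\Theta\sum_j\frac{\delta_I(\phi_j\si_j\chi)^2}{\av{\si_j}_I}.$$
Apply \eqref{bdd} to each $\si_j$ and add. The last terms contribute at most $12\si(R)$. By \eqref{geo}, $\av{\si_j}_R\le10\cdot4^{-j}\av\si_R$. Use the second inequality in \eqref{add} on $R$ and the first one on the ends. This gives
$$\sum_j\partial_\cT(\si_j)\le\partial_\cT(\si)+C\si(R),$$
which completes the proof.
\end{proof}

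\section{Proof of Theorem \ref{square}}

\subsection{A finite model}\label{model}
Fix a cube $Q_0\subset\mathbb R^n$ and an integer $\ell\ge1$. Divide $Q_0$ into $2^{n\ell}$ congruent children, and repeat $N$ times. From now on, cubes are taken from this family, and $M$ denotes the associated maximal operator. No constant below depends on $Q_0$, $\ell$ or $N$.

Digit expansions identify the set of leaves with a product $\Omega$ as in Section 2. The mean of ${\rm e}^{2\pi i\xi\cdot x}$ over a leaf, as a function of the leaf, is a product function times a constant of modulus at most one. Hence Section 2 applies to $\cM^\xi f$ whenever $f$ is constant on leaves.

Let $U,V$ be matrix weights that are constant on leaves. We assume that for some $A>0$ and $q\ge2$, every cube $I$ satisfies
\begin{equation}\label{a2}
\big\|\av U_I^{1/2}\av V_I^{1/2}\big\|^2\le A
\end{equation}
and
\begin{equation}\label{rh}
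\av{w^{1+1/q}}_I^{q/(q+1)}\le2\av w_I\quad\text{for all }w=(Ue,e)\text{ and }w=(Ve,e).
\end{equation}

Our theorems reduce to this model as follows. Given $W\in A_2$ and $f$, let $U$, $V$ and $f_N$ be the conditional expectations of $W$, $W^{-1}$ and $f$ with respect to the leaves. Then \eqref{a2} holds with $A=[W]_{A_2}$. The sharp reverse H\"older inequality \cite{HP} says that
$$\av{w^r}_Q^{1/r}\le2\av w_Q\quad\text{for }1<r\le1+\frac{c(n)}{[w]_{A_\infty}}.$$
With Jensen's inequality, it gives \eqref{rh} with $q=C(n)q_W$. By Cauchy-Schwarz on each leaf,
$$\|V^{-1/2}f_N\|_{L^2(Q_0)}\le\|f\one_{Q_0}\|_{L^2(W)}.$$
As $N\to\infty$, we have $U\to W$ a.e.\ and $f_N\to f$ in $L^1(Q_0)$. By Fatou's lemma, it is enough to prove our estimates in the finite model, for
$$f=V^{1/2}h,\qquad h\text{ constant on leaves}.$$

To accommodate paraproducts later, fix numbers $b_I\ge0$ such that
\begin{equation}\label{carleson}
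\sum_{I\subseteq R}b_I^2|I|\le|R|\quad\text{for all }R.
\end{equation}
Put
$$D_I(f)=\delta_I(f)+b_I|\av f_I|.$$
For a tree $\cT$ and a constant matrix $P$, define
$$S_\cT(P,f)(x)=\sup_\xi\Big(\sum_{I\in\cT,\ I\ni x}D_I(P\cM^\xi f)^2\Big)^{1/2}.$$
Let $S_{\cT,U}f(x)=S_\cT(U(x)^{1/2},f)(x)$. Finally, define $s<2$ by $s'=2+2/q$, and put
$$\si=|h|^s,\qquad\epsilon=\frac2s-1=\frac1{q+1}.$$

\subsection{A local estimate}

\begin{prop}\label{local}
Let $\cT$ be a tree with top $Q$ such that $\av\si_I\le\Lambda$ for all $I\in\cT$. Then
$$\int_Q(S_{\cT,U}f)^2dx\lesssim A\Lambda^\epsilon\big(\si(Q)+|Q|\Ent_Q(\si)\big).$$
\end{prop}

\begin{proof}
For a cube $R$ put $P_R=\av V_R^{1/2}$ and
$$w_R=\|U^{1/2}P_R\|^2,\qquad\omega_R=\|P_R^{-1}V^{1/2}\|,\qquad F_R=P_R^{-1}f.$$
Bound the operator norms by Hilbert-Schmidt norms and use \eqref{a2} and \eqref{rh}. This gives
\begin{equation}\label{red}
\av{w_R}_R\lesssim A,\qquad\av{\omega_R^{s'}}_R\lesssim1,\qquad|F_R|\le\omega_R|h|.
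\end{equation}

Build a family $\mathcal R$, starting with $Q$, as follows. If $R\in\mathcal R$, consider the maximal subcubes on which the mean of one of $w_R$, $\omega_R^{s'}$, $\si$ exceeds six times its mean over $R$. Add those that are not leaves to $\mathcal R$. Let $\cT_R$ be the tree of non-leaf subcubes of $R$ that lie in none of these maximal cubes.

The maximal cubes occupy at most half of $R$. By Doob's $L\log L$ inequality,
\begin{equation}\label{sp}
\sum_{R\in\mathcal R}\si(R)\le2\int_QM(\si\one_Q)\lesssim\si(Q)+|Q|\Ent_Q(\si).
\end{equation}
Since $\cE$ vanishes on leaves, \eqref{size} gives
\begin{equation}\label{tel}
\sum_{R\in\mathcal R}\partial_{\cT_R}(\si)=|Q|\cE_Q(\si)\le2|Q|\Ent_Q(\si).
\end{equation}

For $I\in\cT_R$, H\"older's inequality gives
$$\av{|F_R|^2/\si}_I\le\av{\omega_R^2|h|^{2-s}}_I
\le\av{\omega_R^{s'}}_I^{2/s'}\av\si_I^{\epsilon}\lesssim\av\si_R^\epsilon .$$
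In particular, $\av{|F_R|}_I^2\lesssim\av\si_R^{1+\epsilon}$. So, by \eqref{carleson},
\begin{equation}\label{para}
\sum_{I\in\cT_R}b_I^2\av{|F_R|}_I^2\,w_R(I)\lesssim A\av\si_R^\epsilon\,\si(R).
\end{equation}
Also, for each fixed $x$,
$$D_I\big(U(x)^{1/2}\cM^\xi f\big)^2\le w_R(x)D_I(\cM^\xi F_R)^2.$$
Apply Proposition \ref{ent} to the coordinates of $F_R$, with $w=cw_R/A$, choosing $\chi_x$ to maximize the sum at $x$. Together with \eqref{para}, this yields
$$c\int_R(S_{\cT_R,U}f)^2dx\le A\av\si_R^\epsilon\big(\partial_{\cT_R}(\si)+C\si(R)\big).$$
The expression in brackets is non-negative for every $R\in\mathcal R$. If $\cT_R$ meets $\cT$, then $R\in\cT$, and hence $\av\si_R\le\Lambda$. It remains to sum over $R$ and use \eqref{sp} and \eqref{tel}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{square}]
Take $\ell=1$ and $b_I=0$, so that $|\Delta_Ig|\le2^nD_I(g)$. Normalize $\av\si_{Q_0}=1$. For $k\ge0$, let $Q$ run over the maximal cubes with $\av\si_Q\ge{\rm e}^{kq}$. To each such $Q$ attach the largest tree with top $Q$ on which $\av\si_I<{\rm e}^{(k+1)q}$. These trees cover all non-leaf cubes.

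By Proposition \ref{local}, the integral to be estimated is at most
$$CA\sum_{k\ge0}{\rm e}^{kq\epsilon}\int_{\{M\si\ge{\rm e}^{kq}\}}\si\big(1+\log^+(\si{\rm e}^{-kq})\big).$$
Since $q\epsilon\simeq1$, this is bounded by
$$CA\int\si(M\si)^\epsilon+CAq\int\si^{1+\epsilon}.$$
By the inequalities of H\"older and Doob,
$$\int\si(M\si)^\epsilon\le(1+1/\epsilon)^\epsilon\int\si^{1+\epsilon}.$$
As $\si^{1+\epsilon}=|h|^2$, the total is at most $CAq\|h\|_{L^2}^2$. Any finite family of dyadic cubes lies in a disjoint union of finitely many cubes $Q_0$, so the theorem follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to dyadic operators}
We keep the setting of Section \ref{model}. For each non-leaf $I$, let $A_I$ be a linear operator such that $A_Ig$ is supported on $I$ and constant on the children of $I$. We assume that one of the following two conditions holds for all $I$ and all bounded $g$:
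\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item $\int A_Ig=0$ and $|A_Ig|\le D_I(g)$;
\item $|A_Ig|\le b_ID_I(g)$.
\end{enumerate}
The same bounds then hold for vector functions. For a family $\cT$ of cubes, write $T_\cT=\sum_{I\in\cT}A_I$.

\begin{theorem}\label{dyadic}
Let $\mathcal D$ be the family of all non-leaf cubes. Under \eqref{a2} and \eqref{rh},
$$\Big\|\sup_\xi\big|U^{1/2}T_{\mathcal D}(\cM^\xi V^{1/2}h)\big|\Big\|_{L^2}\lesssim A^{1/2}q\,\|h\|_{L^2}.$$
\end{theorem}

Let us first deduce Theorem \ref{main}. Hyt\"onen's representation theorem \cite{Hy} states that
$$(Tf,g)=c(n,T)\,\E\sum_{i,j\ge0}2^{-\delta\max(i,j)/2}(S^{ij}f,g),\qquad f,g\in L^2,$$
where $\E$ averages over random dyadic grids. The operator $S^{00}$ contains a paraproduct and the adjoint of a paraproduct, with symbols of bounded dyadic BMO norm. Apart from these two terms, $S^{ij}=\sum_IA_I$, where
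$$A_Ig=\sum_{J,K}a_{IJK}(g,h_J)h_K,\qquad|a_{IJK}|\le\frac{|J|^{1/2}|K|^{1/2}}{|I|}.$$
Here $J$ and $K$ lie $i$ and $j$ dyadic generations below $I$, and $h_J,h_K$ are normalized Haar functions of mean zero.

Put $\ell=\max(i,j)+1$, and split the cubes $I$ into $\ell$ classes according to their generation modulo $\ell$. Within one class we are in the setting of Section \ref{model}, and $A_Ig=A_I\Delta_Ig$. So (a) holds up to a factor $C(n)$.

For a paraproduct with symbol $b$, take $\ell=1$ and $b_I=c\|\Delta_Ib\|_\infty$. Its terms $\av g_I\Delta_Ib$ satisfy (a), and the terms of its adjoint satisfy (b), again up to a constant factor.

Every finite partial sum of these series splits over finitely many disjoint cubes $Q_0$. So Theorem \ref{dyadic} and the approximation in Section \ref{model} bound it by $C\ell[W]_{A_2}^{1/2}q_W$. Now fix a finite set of frequencies. By duality, it suffices to estimate
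$$\sum_\xi\big(T(\cM^\xi f),W^{1/2}g_\xi\big),$$
where the $g_\xi$ are bounded, have disjoint bounded supports, and satisfy $\sum\|g_\xi\|_{L^2}^2\le1$. Insert the representation of $T$. Since $\sum_{i,j}\ell\,2^{-\delta\max(i,j)/2}<\infty$, Theorem \ref{main} follows.

\subsection{A pointwise bound by the square function}
This subsection involves no weights. Its estimates hold for all matrices $P$ at once, so that we can later take $P$ depending on $x$. The first lemma uses the method of mixtures for self-normalized martingales; see \cite{PKL}.

\begin{lemma}\label{mix}
Assume {\rm(a)}. Let $g:R\to\mathbb C^d$ with $|g|\le1$, let $\mathcal F$ be any family of non-leaf subcubes of $R$, and let $t\ge1$. Let $\mathcal F_k$ consist of the members of $\mathcal F$ of generation less than $k$. Then, for $x$ outside a set of measure $C{\rm e}^{-t}|R|$, and for all $k$ and all matrices $P$,
$$|PT_{\mathcal F_k}g(x)|^2\lesssim t\Big(\sum_{I\in\mathcal F_k,\ I\ni x}D_I(Pg)^2+{\rm e}^{-2t}\|P\|^2\Big).$$
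\end{lemma}

\begin{proof}
Identify $\mathbb C^d$ with $\mathbb R^{2d}$. The function $\theta\mapsto D_I((g,\theta))$ is a seminorm. By John's theorem, there is a non-negative matrix $\Sigma_I$ with
$$D_I((g,\theta))^2\le\Sigma_I\theta\cdot\theta\le2d\,D_I((g,\theta))^2 .$$
Put $Z_k=T_{\mathcal F_k}g$ and $\Sigma_k=\sum_{I\in\mathcal F_k}\Sigma_I\one_I$. By Hoeffding's lemma, $\exp(Z_k\cdot\theta-\frac12\Sigma_k\theta\cdot\theta)$ is a supermartingale. Average it over a centered Gaussian $\theta$ with covariance ${\rm e}^{2t}$ times the identity. We find that
$$\det(1+{\rm e}^{2t}\Sigma_k)^{-1/2}\exp\Big(\tfrac12(\Sigma_k+{\rm e}^{-2t})^{-1}Z_k\cdot Z_k\Big)$$
is a non-negative supermartingale starting at $1$. It stays below ${\rm e}^t$ outside a set of measure ${\rm e}^{-t}|R|$.

By orthogonality of martingale differences and \eqref{carleson}, $\sum_{I\subseteq R}|I|D_I(g)^2\lesssim|R|$. Hence $\max_k\operatorname{tr}\Sigma_k\le{\rm e}^t$ outside a set of measure $C{\rm e}^{-t}|R|$. Off both sets,
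$$(\Sigma_k+{\rm e}^{-2t})^{-1}Z_k\cdot Z_k\lesssim t.$$
Therefore $|Z_k\cdot\theta|^2\lesssim t(\Sigma_k\theta\cdot\theta+{\rm e}^{-2t}|\theta|^2)$ for all $\theta$. Apply this to the real and imaginary parts of the coordinates of $PZ_k$.
\end{proof}

For a non-leaf $I$, let $\kappa_I(g)$ be the average of $|\av g_J|$ over the children $J$ of $I$. Then $|\av g_I|\le\kappa_I(g)$ and $D_I(g)\le3\kappa_I(g)$.

\begin{lemma}\label{small}
Assume {\rm(a)}. Let $|g|\le1$, $0<\mu\le1$, and $t\ge1+\log(1/\mu)$. Let
$$\mathcal F=\{I\subseteq R:\ \kappa_I(g)\le2\mu\}.$$
Then $\max_k|T_{\mathcal F_k}g|\lesssim t\sqrt\mu$ outside a set of measure $C{\rm e}^{-t}|R|$.
\end{lemma}

\begin{proof}
The function $\varphi(z)=(|z|^2+\mu^2)^{1/2}$ is convex, and its Hessian is at least $c/\mu$ on $\{|z|\le3\mu\}$. Thus, for $|z|\le2\mu$ and all $y$,
$$\varphi(z+y)-\varphi(z)-\nabla\varphi(z)\cdot y\ge\frac{c|y|^2}{\mu+|y|}.$$
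The right side is a convex function of $|y|$, and $\delta_I(g)\le4\mu$ for $I\in\mathcal F$. By Jensen's inequality,
$$\big\langle\varphi(\av g_I+\Delta_Ig)\big\rangle_I-\varphi(\av g_I)\ge c\,\delta_I(g)^2/\mu\qquad(I\in\mathcal F).$$
The left side is non-negative for every $I$, and it telescopes. Using also \eqref{carleson}, we get, for every cube $K\subseteq R$,
$$\sum_{I\in\mathcal F,\ I\subseteq K}|I|D_I(g)^2\lesssim\mu|K|.$$
By the John-Nirenberg inequality for Carleson sequences, $\sum_{I\in\mathcal F}D_I(g)^2\one_I\lesssim t\mu$ outside a set of measure $C{\rm e}^{-t}|R|$. Now apply Lemma \ref{mix}.
\end{proof}

\begin{prop}\label{point}
Let $g:Q\to\mathbb C^d$ with $|g|\le1$, and let $L\ge1$. There is a union of leaves $E\subset Q$, with $|E|\le{\rm e}^{-L}|Q|$, having the following property. If $\cT$ is a tree with top $Q$ and no member of $\cT$ is contained in $E$, then for all $x\in Q$, all $\xi$ and all matrices $P$,
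\begin{equation}\label{pt}
|PT_\cT(\cM^\xi g)(x)|\lesssim\sqrt L\,S_\cT(P,g)(x)+{\rm e}^{-L}\|P\|.
\end{equation}
\end{prop}

\begin{proof}
Write $Q=I_0\supset I_1\supset\cdots$ for the cubes containing $x$. It suffices to find $E$ such that, for $x\notin E$ and all $k,\xi,P$,
\begin{multline}\label{chain}
\Big|P\sum_{i<k}A_{I_i}(\cM^\xi g)(x)\Big|\\
\lesssim\sqrt L\,\sup_\zeta\Big(\sum_{i<k}D_{I_i}(P\cM^\zeta g)^2\Big)^{1/2}+{\rm e}^{-L}\|P\|.
\end{multline}
Indeed, let $x\in Q$ be arbitrary, and let $I_k$ be the smallest member of $\cT$ containing it. Both sides of \eqref{chain} are constant on $I_k$, and $I_k$ contains a point outside $E$. The remaining term, with $i=k$, is at most $D_{I_k}(P\cM^\xi g)$.

In case (b), take $E=\{\sum_{I\subseteq Q}b_I^2\one_I>CL\}$. The John-Nirenberg and Cauchy-Schwarz inequalities then give the result. From now on assume (a).

\emph{Selection of frequencies.}
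Let $0<\la<1/10$ and $K=\lceil\la^{-3}\rceil$. Let $\varrho_I$ be the side length of the children of $I$. Go through the non-leaf cubes $I\subseteq Q$ in order of decreasing size. At $I$, select pairs $(I,\zeta)$ one at a time, as long as it is possible to satisfy the following conditions:
\begin{itemize}
\item $\kappa_I(\cM^\zeta g)\ge\la$;
\item $|\zeta-\zeta'|_\infty>K/\varrho_I$ for every pair $(I',\zeta')$ already selected with $I'\supseteq I$;
\item fewer than $K$ pairs $(I',\zeta')$ with $I'\supseteq I$ have been selected.
\end{itemize}
Let $\Sigma$ be the sum of $|I|$ over the selected pairs.

For each selected pair there is a function $\psi=\cM^{-\zeta}\theta$ with $\int(g,\psi)\ge\la|I|$. Here $\theta$ is supported on $I$ and equals a constant unit vector on each child of $I$. Suppose that $\psi'$ belongs to an earlier pair whose cube meets $I$. Integrating over each child of $I$ gives $|\int(\psi,\psi')|\le|I|/(\pi K)$. There are fewer than $K$ such earlier pairs. Hence
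$$\la\Sigma\le|Q|^{1/2}\Big\|\sum\psi\Big\|_{L^2}\le(2|Q|\Sigma)^{1/2},$$
that is, $\Sigma\le2\la^{-2}|Q|$.

The set of points lying in the cubes of $K$ selected pairs therefore has measure at most $2\la|Q|$. For $x$ outside this set, the third condition never stopped the selection. Thus:
\begin{equation}\label{near}
\parbox{0.82\textwidth}{if $\kappa_{I_i}(\cM^\xi g)\ge\la$, then some selected pair $(J,\zeta)$ has $J\supseteq I_i$ and $|\xi-\zeta|_\infty\le K/\varrho_{I_i}$.}
\end{equation}

\emph{The exceptional set.}
Perform the selection for each $\la_j=\exp(-2^jC_0L)$, $j\ge0$, and put $t_j=3\log(1/\la_j)$. For each pair $(J,\zeta)$ selected at level $j$, apply one of the preceding lemmas to $\cM^\zeta g$ on $J$, with $t=t_j$:
\begin{itemize}
\item for $j=0$, Lemma \ref{mix}, with $\mathcal F$ the family of all non-leaf subcubes of $J$;
\item for $j\ge1$, Lemma \ref{small}, with $\mu=\la_{j-1}$.
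\end{itemize}
Let $E$ be the union of all the exceptional sets that have appeared. Then
$$|E|\lesssim\sum_j(\la_j+\la_j^{-2}{\rm e}^{-t_j})|Q|,$$
so $|E|\le{\rm e}^{-L}|Q|$ if $C_0=C_0(n,d)$ is large.

\emph{The estimate.}
Fix $x\notin E$ and $\xi$. Put $\la_{-1}=\infty$. For $j\ge0$, let $\mathcal B_j$ be the set of indices $i<k$ such that
$$\la_j\le\max_{i'\le i}\kappa_{I_{i'}}(\cM^\xi g)<\la_{j-1}.$$
Each $\mathcal B_j$ is an interval of integers. Indices belonging to no $\mathcal B_j$ contribute zero to \eqref{chain}.

Suppose that $\mathcal B_j$ is non-empty, with first element $i_0$. Then $\kappa_{I_{i_0}}(\cM^\xi g)\ge\la_j$. By \eqref{near}, there is a pair $(J,\zeta)$ of level $j$ with $J\supseteq I_{i_0}$ and
$$|\xi-\zeta|\operatorname{diam}I_i\lesssim\la_j^{-3}2^{-(i-i_0)}\qquad(i>i_0).$$
Remove the first $\lceil Ct_j\rceil$ indices from $\mathcal B_j$, and call the rest $\mathcal B_j'$. On $I_i$, replace the function ${\rm e}^{2\pi i(\xi-\zeta)\cdot y}$ by its value $\vartheta$ at $y=x$. Since $|A_Ip|\le3\sup_I|p|$ for any $p$, we obtain, for large $C$,
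\begin{gather*}
\sum_{i\in\mathcal B_j'}\big|A_{I_i}(\cM^\xi g)(x)-\vartheta A_{I_i}(\cM^\zeta g)(x)\big|\le\la_j,\\
\kappa_{I_i}(\cM^\zeta g)\le\kappa_{I_i}(\cM^\xi g)+\la_j\qquad(i\in\mathcal B_j').
\end{gather*}

Let $j\ge1$. Each removed term has modulus at most $3\la_{j-1}$. All cubes $I_i$ with $i\in\mathcal B_j'$ belong to the family of Lemma \ref{small}. So the sum of $A_{I_i}(\cM^\zeta g)(x)$ over $\mathcal B_j'$ is a difference of two of the partial sums bounded in that lemma. In total, the blocks with $j\ge1$ contribute to \eqref{chain} at most
$$C\|P\|\sum_{j\ge1}t_j\la_{j-1}^{1/2}\lesssim{\rm e}^{-L}\|P\|.$$

Let $j=0$. There are $O(L)$ removed terms, and we bound their sum by Cauchy-Schwarz. The sum of $A_{I_i}(\cM^\zeta g)(x)$ over $\mathcal B_0'$ is a difference of two partial sums bounded in Lemma \ref{mix}, with $t_0\simeq L$. This proves \eqref{chain}.
\end{proof}

\subsection{Proof of Theorem \ref{dyadic}}
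Recall that $f=V^{1/2}h$ and $\si=|h|^s$. Let $s<r_1<r<2$ be equally spaced. The gaps between these numbers are comparable to $1/q$.

\emph{The estimate on one cube.}
Fix a non-leaf cube $Q$, and let $a_Q=\av{|h|^r}_Q^{1/r}$. We construct a set $E(Q)\subset Q$ with $|E(Q)|\le{\rm e}^{-q}|Q|$ and the following property. If $\cT$ is the tree of non-leaf cubes $I\subseteq Q$ not contained in $E(Q)$, then the function
$$\Psi_Q=\sup_\xi|U^{1/2}T_\cT(\cM^\xi f)|$$
satisfies
\begin{equation}\label{one}
\|\Psi_Q\|_{L^2}\lesssim A^{1/2}q\,a_Q|Q|^{1/2}.
\end{equation}

If $a_Q=0$, take $E(Q)=\emptyset$. Otherwise put $F=P_Q^{-1}f/a_Q$. By \eqref{red}, $\av{|F|}_Q\lesssim1$. Divide $Q$ into the sets
$$\Gamma_0=\{|F|\le{\rm e}^q\},\qquad\Gamma_j=\{{\rm e}^{jq}<|F|\le{\rm e}^{(j+1)q}\}\quad(j\ge1).$$
Then $|\Gamma_j|\lesssim{\rm e}^{-jq}|Q|$. Let $E_j$ be the set given by Proposition \ref{point} for $g={\rm e}^{-(j+1)q}F\one_{\Gamma_j}$ and $L=2(j+1)q$. Put
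$$E(Q)=\{M(\si\one_Q)>{\rm e}^{2q}a_Q^s\}\cup\bigcup_jE_j.$$
Then $|E(Q)|\le3{\rm e}^{-2q}|Q|\le{\rm e}^{-q}|Q|$. Use \eqref{pt} with $P=a_Q{\rm e}^{(j+1)q}U(x)^{1/2}P_Q$, and sum over $j$. On $Q$ we obtain
\begin{equation}\label{dom}
\Psi_Q\lesssim\sum_{j\ge0}\sqrt{(j+1)q}\;S_{\cT,U}(f\one_{\Gamma_j})+a_Qw_Q^{1/2}.
\end{equation}

Let $\si_j=\si\one_{\Gamma_j}$. For $p>1$, Jensen's inequality gives $\Ent_Q(\si_j)\le p'\av{\si_j^p}_Q^{1/p}$. Take $p=r_1/s$ and apply H\"older's inequality:
\begin{align*}
\av{\si_j}_Q+\Ent_Q(\si_j)&\lesssim q\,\av{|h|^{r_1}\one_{\Gamma_j}}_Q^{s/r_1}\\
&\le q\,a_Q^s\big(|\Gamma_j|/|Q|\big)^{s/r_1-s/r}\lesssim q\,a_Q^s{\rm e}^{-cj}.
\end{align*}
On $\cT$ the means of $\si_j$ are at most $\Lambda={\rm e}^{2q}a_Q^s$, and $\Lambda^\epsilon\le{\rm e}^2a_Q^{2-s}$. Proposition \ref{local}, applied to $h\one_{\Gamma_j}$, now gives
$$\|S_{\cT,U}(f\one_{\Gamma_j})\|_{L^2}^2\lesssim Aq\,a_Q^2|Q|\,{\rm e}^{-cj}.$$
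With \eqref{dom} and \eqref{red}, this proves \eqref{one}.

\emph{Iteration.}
Let $\mathcal S_0=\{Q_0\}$. Let $\mathcal S_{i+1}$ consist of the maximal non-leaf cubes contained in the sets $E(Q)$, $Q\in\mathcal S_i$. The trees attached to all these cubes partition $\mathcal D$. Put
$$O_i=\bigcup_{Q\in\mathcal S_i}Q,\qquad\Psi_i=\sum_{Q\in\mathcal S_i}\Psi_Q .$$
We have to estimate $\|\sum_i\Psi_i\|_{L^2}$. By construction,
\begin{equation}\label{thin}
|Q\cap O_{i+k}|\le{\rm e}^{-kq}|Q|\qquad(Q\in\mathcal S_i).
\end{equation}
Since this decay is at the rate ${\rm e}^{-q}$, the summation will cost only a constant.

Let $Q'\in\mathcal S_{i+1}$ lie in $Q\in\mathcal S_i$, and let $\cT$ be the tree of $Q$. Each function $T_\cT(\cM^\xi f)$ is constant on $Q'$. So on $Q'$ we have $\Psi_i^2=\sup_{z\in Z}(Uz,z)$ for a compact set $Z\subset\mathbb C^d$. Choose in $Z$ a basis $\{z_l\}$ of its span with maximal determinant. Every $z\in Z$ is a combination of the $z_l$ with coefficients of modulus at most one. Hence
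$$\Psi_i^2\simeq\sum_l(Uz_l,z_l)\quad\text{on }Q'.$$
By \eqref{rh}, H\"older's inequality and \eqref{thin},
$$\|\Psi_i\one_{O_{i+k}}\|_{L^2}\lesssim{\rm e}^{-ck}\|\Psi_i\|_{L^2}.$$
Since $\Psi_{i+k}$ is supported on $O_{i+k}$, expanding the square and using \eqref{one} gives
$$\Big\|\sum_i\Psi_i\Big\|_{L^2}^2\lesssim\sum_i\|\Psi_i\|_{L^2}^2\lesssim Aq^2\sum_i\sum_{Q\in\mathcal S_i}a_Q^2|Q|.$$

Finally, let $h_k=h\one_{O_k\setminus O_{k+1}}$. We have $q(1/r-1/2)\ge c$. So, for $Q\in\mathcal S_i$, H\"older's inequality and \eqref{thin} give
$$a_Q\le\sum_{k\ge0}\av{|h_{i+k}|^r}_Q^{1/r}\le\sum_{k\ge0}{\rm e}^{-ck}\av{|h_{i+k}|^2}_Q^{1/2}.$$
Therefore
$$\sum_i\sum_{Q\in\mathcal S_i}a_Q^2|Q|\lesssim\sum_{k\ge0}{\rm e}^{-ck}\sum_i\|h_{i+k}\|_{L^2}^2\lesssim\|h\|_{L^2}^2.$$
This proves Theorem \ref{dyadic}, and with it Theorem \ref{main}. \qed

\section{Remarks and complements}\label{last}

\subsection{Consequences for scalar weights}
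Let $\alpha_p$ be the infimum of the exponents $\alpha$ for which $\|\mathcal C\|_{L^p(w)}\le c(p,\alpha)[w]_{A_p}^\alpha$ for all scalar $w\in A_p$. Theorem \ref{main} and sharp extrapolation \cite{D} give
$$\|\mathcal C\|_{L^p(w)}\le c(p)[w]_{A_p}^{\frac32\max(1,\frac1{p-1})}\qquad(1<p<\infty).$$
This improves the exponent $\max(p',\frac2{p-1})$ for $p<3$.

In \cite[Section 4.1]{L}, the value $\alpha_p=\frac2{p-1}$ for $p\le2$ was derived from two conjectures: the $L\log L$ conjecture, and the conjecture that $\|\mathcal C\|_{L^p}\simeq(p-1)^{-2}$ as $p\to1$. Our bound rules out this value. The duality argument given there also turns our bound into $\|\mathcal C\|_{L^p}\lesssim(p-1)^{-3/2}$ for $1<p\le2$. So the second conjecture is false.

\subsection{What remains open}
The lower bound in Corollary \ref{carl} needs $d\ge2$. For scalar weights we obtain only $1\le\alpha_2\le3/2$. We also make no claim of sharpness for $p\ne2$.

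Our proof produces three square roots. Two come from Theorem \ref{square}, whose linear bound is sharp even for scalar weights. The third is the factor $\sqrt L$ in Proposition \ref{point}, used with $L\simeq q_W$. For matrix weights, Theorem A shows that this factor cannot be avoided even without modulations. Proposition \ref{point} shows that the same factor also pays for the supremum over all frequencies. Any improvement for scalar weights along these lines has to come from this step.

\end{document}
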